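\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cl{{\mathcal L}}
\def\cj{{\mathcal J}}

\begin{document}

\title{On the nearby Lagrangian conjecture for open surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider exact Lagrangians in the cotangent bundle of an open surface which agree with the zero section outside a compact set. For every such surface we show that they are unknotted and form a weakly contractible space. It follows that an exact Lagrangian in the cotangent bundle of any closed surface is Hamiltonian isotopic to the zero section as soon as it meets one fiber transversally in a single point.
\end{abstract}

\maketitle

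\section{Introduction}

Arnold's nearby Lagrangian conjecture predicts that a closed exact Lagrangian in a cotangent bundle is Hamiltonian isotopic to the zero section. A counterexample in high dimension was recently announced in \cite{oa}. In dimension $4$ the conjecture holds for the sphere and the projective plane \cite{hi04,hi12}, the torus \cite{dgi} and the Klein bottle \cite{gwy}, and there is an analogue for pinwheels \cite{abh}.

This paper concerns the relative form of the conjecture, where the base is open and the Lagrangian is standard at infinity. It goes back to Eliashberg and Polterovich \cite{ep}, who settled the case of the plane. Dimitroglou Rizell \cite{dr} treated the cylinder, and Wang \cite{wang} studied the pair of pants in the smooth category. For open Riemann surfaces of arbitrary genus, C\^ot\'e and Dimitroglou Rizell \cite{cdr} proved a uniqueness theorem for cotangent fibers. We are not aware of a Hamiltonian uniqueness theorem for the zero section of any open surface of negative Euler characteristic.

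Let $\Sigma$ be a compact connected surface with nonempty boundary, possibly nonorientable. On $T^*\Sigma$ we put $\lambda=-p\,dq$ and $\omega=d\lambda$. Let $\cl(\Sigma)$ be the set of compact Lagrangian surfaces $L\subset T^*\Sigma$ with $\partial L=\partial\Sigma$ such that
\begin{itemize}
\item over a neighborhood of $\partial\Sigma$, the surface $L$ is the zero section;
\item $\lambda|_L=df$ for a function $f$ vanishing near $\partial L$.
\end{itemize}
A \emph{family} in $\cl(\Sigma)$ is smooth, has a compact parameter space, and is standard over a common neighborhood of $\partial\Sigma$.

\begin{theorem}\label{main}
Every $L\in\cl(\Sigma)$ is the image of the zero section under a Hamiltonian isotopy with compact support in $T^*(\operatorname{int}\Sigma)$. Moreover $\cl(\Sigma)$ is weakly contractible: every family parametrized by a sphere extends over the ball.
\end{theorem}

Passing to a compact subsurface, we get the same statement for any open surface. The normalization of $f$ is necessary for the conclusion. If $f$ is only locally constant near $\partial L$, a fiberwise translation by an exact form restores it.

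\begin{corollary}\label{closed}
Let $Q$ be any closed connected surface and $L\subset T^*Q$ a closed exact Lagrangian. If $L$ meets some cotangent fiber transversally in exactly one point, then $L$ is Hamiltonian isotopic to the zero section.
\end{corollary}

For closed surfaces the conjecture is therefore equivalent to the claim that this hypothesis can be achieved by a Hamiltonian isotopy. We do not prove that claim, and closed surfaces of higher genus are not settled here.

The proof of Theorem \ref{main} cuts $\Sigma$ along arcs until only a disk remains. It combines explicit isotopies (Section 2) with holomorphic curves (Section 3). From the obstructions of Hind \cite{hi24} we take the idea of stretching a holomorphic foliation along the Lagrangian and identifying the broken leaves, which we use to move the Lagrangian into a cotangent bundle where a classification is known. This builds on \cite{dgi,hk}; see \cite{th} for a version with Legendrian boundary. Our constructions, like his, move a Lagrangian in the reduction of a hypersurface. The use of hypersurfaces without recurrent characteristics is due to \cite{ep}, and we obtain ours by filling with holomorphic disks as in \cite{gr,el}.

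The new point is the choice of foliation. Our leaves are disks lying over an arc, with two sides pinned to the cotangent fibers at its ends. As $L$ meets each of these fibers once, a leaf can break along $L$ in only one way, whatever the topology of $\Sigma$.

\section{Constructions}

Here we reduce Theorem \ref{main} to the existence of certain hypersurfaces. Let $\alpha\subset\Sigma$ be a properly embedded arc. Choose a band around it with coordinates $(x,y)\in[0,2]\times(-\epsilon,\epsilon)$, so that $\alpha=\{y=0\}$. With dual coordinates $(u,v)$ we have $\omega=dx\wedge du+dy\wedge dv$. The characteristics of the hypersurface $H_0=\{y=0\}$ are the lines on which only $v$ varies, and its reduction is the strip $T^*\alpha$.

A \emph{wall} is a properly embedded hypersurface $H\subset T^*\Sigma$ which agrees with $H_0$ outside a compact subset of $T^*(\operatorname{int}\Sigma)$, and on which every characteristic runs from $v=-\infty$ to $v=+\infty$. The position of a characteristic for $v\ll0$ defines a reduction map $H\to T^*\alpha$. We say that $H$ is \emph{adapted} to $L$ if it meets $L$ transversally in a single arc, and the reduction map is injective on this arc.

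\begin{proposition}\label{con}
Let $H_t$, $0\le t\le1$, be a smooth path of walls starting at $H_0$, with $H_1$ adapted to $L\in\cl(\Sigma)$. Then $L$ is joined in $\cl(\Sigma)$ to a Lagrangian which is the zero section over a neighborhood of $\alpha$. The same holds in families.
\end{proposition}

\begin{proof}
We apply three Hamiltonian isotopies, each vanishing over a neighborhood of $\partial\Sigma$.

\medskip
\noindent{\bf 1. Moving the wall.}
Following characteristics gives diffeomorphisms $\iota_t:H_0\to H_t$ with $\iota_t^*\omega=dx\wedge du$. We take them to be the identity when $v\ll0$, and when $(x,u)$ is outside a compact subset of the interior of $T^*\alpha$. The form $\iota_t^*\omega$ is independent of $t$, so the $1$-form $\iota_t^*(\omega(\partial_t\iota_t,\cdot))$ is closed. It has a primitive $h_t$ which vanishes in the two regions just described. For $v\gg0$ the velocity $\partial_t\iota_t$ is tangent to $H_0$, so there $h_t$ depends only on $(x,u)$.

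Extend $h_t\circ\iota_t^{-1}$ to a function supported near $H_t$, which for $v\gg0$ is the product of a function of $(x,u)$ and a cutoff in $y$. Its Hamiltonian flow $\psi_t$ is complete. Along $H_t$ the generating vector field differs from $\partial_t\iota_t$ by a characteristic vector, so $\psi_t(H_0)=H_t$. Hence $H_0$ is adapted to $L'=\psi_1^{-1}(L)$.

\medskip
\noindent{\bf 2. Isotopy in the reduction.}
As $L'$ is Lagrangian and transverse to $H_0$, the arc $L'\cap H_0$ is nowhere tangent to the characteristics. It therefore projects to an embedded arc $\beta\subset T^*\alpha$, which is standard near its ends. We have $\int_\beta u\,dx=0$, because the primitive of $\lambda|_{L'}$ vanishes at both ends.

The space of such arcs is contractible. Without the integral condition this follows from Smale's theorem on diffeomorphisms of the disk, and the integral can be corrected by translating $u$ by a multiple of a fixed bump function of $x$. The resulting isotopy from $\beta$ to $\{u=0\}$ is generated by Hamiltonians $k_t(x,u)$ with compact support in the open strip. We apply the flow of $k_t(x,u)\chi(y)$, where $\chi$ is a cutoff equal to $1$ near $0$. This preserves $H_0$.

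\medskip
\noindent{\bf 3. Fiberwise translation.}
The Lagrangian now meets $H_0$ transversally in an arc projecting diffeomorphically to $\alpha$. Over a thin band around $\alpha$ it is therefore the graph of $dG$, where $G$ vanishes near both ends. We translate by $-t\,d(\chi(y)G)$, with $\chi$ supported in this band.

All choices were made from contractible sets, so the construction applies to families.
\end{proof}

We also need to know the topology of $L$. By Abouzaid and Kragh \cite{ab,kr}, a closed connected exact Lagrangian in the cotangent bundle of a closed connected manifold projects to the base by a homotopy equivalence.

\begin{lemma}\label{top}
For $L\in\cl(\Sigma)$ there is a diffeomorphism $\Sigma\to L$, equal to the identity near the boundary, whose composition with the projection is homotopic to the identity relative to $\partial\Sigma$. Such diffeomorphisms can be chosen smoothly in families.
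\end{lemma}

\begin{proof}
Attaching the zero section of a second copy of $\Sigma$ makes $L$ into a closed exact Lagrangian $\widehat L$ in the cotangent bundle of the double. Each component of $\widehat L$ projects onto the double, and there is only one sheet over the second copy. So $\widehat L$ is connected and its projection is a homotopy equivalence. The mod $2$ degree over $\Sigma$ shows that a component of $L$ containing one boundary circle contains them all. Thus $L$ is connected too.

If $\Sigma$ is a disk then so is $L$. Otherwise $L$ is $\pi_1$-injective in $\widehat L$, so $L\to\Sigma$ is $\pi_1$-injective. It is the identity on the boundary, so by Nielsen's theorem \cite[Theorem 13.1]{he} it is homotopic, relative to the boundary, to a diffeomorphism. Two choices are isotopic \cite{eps}, and the identity component of the group of diffeomorphisms fixing the boundary is contractible \cite{es}. This gives the statement for families.
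\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A path in $\cl(\Sigma)$ is an exact Lagrangian isotopy whose primitives vanish near the boundary. It is therefore generated by a Hamiltonian with compact support in $T^*(\operatorname{int}\Sigma)$, and it suffices to prove the second assertion. We use induction on $b_1(\Sigma)$.

If $\Sigma$ is a disk then so are all elements of $\cl(\Sigma)$. The assertion is then the theorem of Eliashberg and Polterovich \cite[Theorem 1.1.A]{ep}, that the space of Lagrangian planes in $T^*\RR^2$ agreeing with the zero section outside a compact set is contractible.

Otherwise, Proposition \ref{walls} below and Proposition \ref{con} deform any family to one which is standard over a band around a nonseparating arc. The primitives vanish on this band, since it meets $\partial\Sigma$. Removing a thinner band and rounding corners leaves a connected surface $\Sigma'$ with $b_1(\Sigma')=b_1(\Sigma)-1$, and a family in $\cl(\Sigma')$. This family contracts by induction.
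\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Over a small disk in $Q$, the surface $L$ is the graph of some $dG$. Extend $G$ to $Q$ and translate by $-dG$. Then $L$ is the zero section over a smaller disk, and we apply Theorem \ref{main} to the complement of a still smaller one.
\end{proof}

\section{Foliations}

The following result completes the proof of Theorem \ref{main}.

\begin{proposition}\label{walls}
Suppose that $\Sigma$ is not a disk. There is a nonseparating arc $\alpha$ with the following property. After a fiberwise rescaling of $L\in\cl(\Sigma)$, there is a smooth path of walls from $H_0$ to a wall adapted to $L$. The same holds in families.
\end{proposition}

Rescaling gives a path in $\cl(\Sigma)$, so it does not affect the application above. We write the proof for a single $L$. Each choice will be either an element of a contractible space or a sufficiently small constant, which can be taken uniformly over a family.

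\subsection{Walls from almost complex structures}

\subsubsection{A convex domain.}

The surface $\Sigma$ is obtained by attaching cylinders to a spine, which is either a circle or a graph whose vertices have valence at least $3$. Give the cylinders flat metrics of height $1$. The cone angles are at least $3\pi$, so rounding off the cone points gives a smooth metric of nonpositive curvature. Let $\alpha$ be the segment of length $2$ which crosses a nonseparating edge orthogonally at its midpoint.

The metric is flat near $\alpha$ and a product near $\partial\Sigma$. We take $(x,y)$ to be flat coordinates, and write $s$ for the distance to $\partial\Sigma$. When convenient we extend $\Sigma$ by infinite cylinders. By nonpositive curvature, no nonconstant geodesic loop is contractible, and $\alpha$ is the only geodesic in its homotopy class relative to its ends. Let $F_-$ and $F_+$ be the cotangent fibers over these ends.

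For a positive function $\gamma$ on $T^*\Sigma$, let $J^\gamma$ send the horizontal lift of a vector to $\gamma$ times the dual vertical vector. This almost complex structure is compatible with $\omega$. In flat coordinates $J^\gamma\partial_x=\gamma\partial_u$ and $J^\gamma\partial_y=\gamma\partial_v$. With the convention $d^c\varphi=-d\varphi\circ J$ we have
\begin{equation}\label{dc}
d^c(|p|^2/2)=\gamma\lambda.
\end{equation}
We write $J_0$ for the structure with $\gamma=1$.

Rescale so that $L\subset\{|p|<1\}$, and shrink $\epsilon$ so that $L$ is standard over $\{s\le3\epsilon\}$. Put
$$U=\{\varphi\le1\},\qquad \varphi=h(|p|^2)+k(s).$$
Here $h\ge0$ is convex and vanishes exactly on $[0,9]$, while $k\geq 0$ is convex, equals $1$ at $0$ and vanishes for $s\ge\epsilon$. The function $\varphi$ is $J_0$-plurisubharmonic, and $\partial U\cap\{|p|\le3\}$ lies in $\{s=0\}$.

Over the collar $\{s\le\epsilon\}$, fixing $s$ and its dual coordinate defines a foliation by symplectic cylinders. Let $\cj$ be the space of tame almost complex structures which equal $J_0$ on $\{|p|\ge1\}$ and make these cylinders holomorphic. It is contractible, and the complex tangencies of $\partial U$ are the same for all $J\in\cj$.

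The disks $D_c=U\cap\{y=0,\ v=c\}$ are $J_0$-holomorphic, and they are $J$-holomorphic for every $J\in\cj$ when $|c|\ge1$. The annulus
$$S=\bigcup_{|c|\le2}\partial D_c\subset\partial U$$
is totally real. The complex tangencies of $\partial U$ cut out a line field on $S$ transverse to each $\partial D_c$. Its integral curves are thus arcs crossing $S$, which we call \emph{meridians}. The annulus contains the squares $\{|u|,|v|\le2\}\subset F_\pm$, which we call its \emph{faces}. On the faces the meridians are the segments with $u$ constant.

\subsubsection{Filling by disks.}

\begin{lemma}\label{fill}
For $J\in\cj$ there are pairwise disjoint embedded $J$-holomorphic disks $D_c(J)\subset U$, $|c|\le2$, depending smoothly on $c$ and $J$, with the following properties.
\begin{enumerate}
\item $D_c(J)=D_c$ for $|c|\ge1$. Together with the remaining part of $H_0\cap U$, the disks form an embedded hypersurface, transverse to $\partial U$.
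\item Their boundaries foliate $S$ and cross each meridian once, transversally. The boundary of $D_c(J)$ passes through the point $(u,v)=(0,c)$ of $F_-$.
\item Their areas are bounded by a constant $A$ independent of $J$.
\item Every embedded $J$-holomorphic disk in $U$ with boundary on $S$ which is disjoint from $D_{-2}$ is one of the $D_c(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual filling argument \cite{gr,el,gz}. We go through it because $\partial U$ is only weakly convex.

Consider a nonconstant holomorphic disk in $U$ with boundary on $S$. Near a point mapped to $\partial U\cap\{|p|>1\}$, the pullback of $\varphi$ is subharmonic. Near a point mapped to $\partial U\cap\{|p|<3\}$, let $s'$ be the coordinate dual to $s$. As the cylinders are holomorphic, on the disk we have $ds'=a\,ds+b*ds$ with $b$ nowhere zero. Applying $d$ gives an elliptic equation for $s$ without zeroth order term. So the strong maximum principle and the Hopf lemma hold near all of $\partial U$.

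The disk cannot lie in $\partial U$, since its boundary would then lie in a meridian and its area would vanish. Hence its interior avoids $\partial U$, it is transverse to $\partial U$, and its boundary is positively transverse to the meridians.

Next, an intersection of two distinct embedded disks of this kind persists under small holomorphic deformations. In the interior this is positivity of intersections. At a boundary point, either the boundaries cross transversally in $S$, or one disk is locally a graph over the other. In the second case the graphing function solves a Cauchy--Riemann type equation with real boundary values. By the similarity principle and reflection it has a zero of positive order, which persists; compare \cite{gz}.

We now continue the family starting from $D_{-2}$. The normal bundle of each disk has Maslov index $0$. By automatic transversality \cite{hls} the disk is regular, and lies in a one-parameter family whose normal variation vanishes nowhere. So we may use the parameter $c$ of (2). The set of pairs $c<c'$ for which the two disks meet is open and closed, and it misses a neighborhood of the diagonal. It is therefore empty. The same open and closed argument shows that a disk of the family can meet one of the $D_{c'}$, $|c'|\ge1$, only by coinciding with it.

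Each boundary crosses the meridians once, so it bounds an annulus in $S$ together with $\partial D_{-2}$. Stokes' theorem gives (3). In a Gromov limit there are no spheres, as $\omega$ is exact. There is only one nonconstant disk, as the boundary of each winds positively around $S$. The limit is embedded near its boundary, and hence everywhere, because interior singularities persist \cite[Appendix E]{ms}. So the family continues up to $c=2$, and by regularity it depends smoothly on $J$.

Finally, if a disk as in (4) were not in the family, the open and closed argument would make it disjoint from every $D_c(J)$. This is impossible since their boundaries cover $S$.
\end{proof}

We call the $D_c(J)$ the \emph{leaves} of $J$.

\subsubsection{Straightening near the boundary.}

\begin{lemma}\label{straight}
Extend the hypersurface of Lemma \ref{fill} by $H_0$ outside $U$. After a modification in an arbitrarily thin layer along $S$ it becomes a wall, on which no characteristic meets a modified leaf twice. No modification is made where the hypersurface already agrees with $H_0$ near $S$. This can be done in families.
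\end{lemma}

\begin{proof}
Let $\tau=1-\varphi$, which is independent of $y$. Near $S$ the hypersurface is a graph $y=\eta(x,u,v)$, with $\eta=0$ when $\tau=0$. We replace $\eta$ by $\chi(\tau)\eta$, where $\chi$ rises from $0$ near $\tau=0$ to $1$ within a thin layer and $|\tau\chi'|$ is small. A logarithmic cutoff has these properties. The leaves are carried along by changing only their $y$ coordinate.

Let $T$ be tangent to the boundary of a leaf, and write $JT=n+b\,\partial_y$ with $n$ tangent to $H_0$. Along $S$ the structure $J$ preserves the span of $\partial_y$ and $\partial_v$. The vector $T$ is not in this span, being transverse to the meridians. Hence
$$\omega(T,n)=dx\wedge du\,(T,JT)>0.$$
Also $\omega(T,JT)>0$, so $\omega(T,n+t\,b\,\partial_y)>0$ for $0\le t\le1$. In the layer, the tangent planes of the modified leaves are as close as we like to planes spanned by such pairs. So the modified leaves are symplectic.

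The leaf parameter, extended by $v$ where $|v|\ge1$ on $H_0$, is therefore strictly monotone along characteristics in $U$. Every characteristic thus leaves $U$ in both directions. It leaves where the hypersurface equals $H_0$, and continues as a line parallel to $\partial_v$. Since $H_0\cap U$ is convex it does not return.
\end{proof}

As $\cj$ is contractible, it remains to find one $J\in\cj$ whose wall is adapted to $L$.

\subsection{Leaves meeting the Lagrangian}

\subsubsection{Outline.}

We stretch the neck along $L$ twice. The first stretching shows that the leaves which come close to $L$ converge there to standard strips over an arc. We use this to build a thin family of disks which are exactly standard near $L$. Keeping these disks holomorphic, we stretch again and find that all other leaves are disjoint from $L$.

\subsubsection{Neck stretching.}

The diffeomorphism of Lemma \ref{top} extends to a symplectic embedding $\Phi$ of a disk cotangent bundle of $\Sigma$ into $\{|p|<1\}$, equal to the identity over $\{s\le2\epsilon\}$. We take the bundle so thin that no other point is mapped over $\{s\le\epsilon\}$. Write $N_r=\Phi(\{|p|\le r\})$. From now on, coordinates and norms near $L$ are those transported by $\Phi$.

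The form $\Phi^*\lambda-\lambda$ has a primitive which vanishes over the collar, because $L\in\cl(\Sigma)$. Cutting off this primitive, we obtain $r_0>0$ and a form $\lambda'$ with $d\lambda'=\omega$, which equals $\Phi_*\lambda$ on $N_{r_0}$ and $\lambda$ near $\partial U$.

Fix a smooth convex function $g$ with $g(t)=1$ for $t\le1/2$ and $g(t)=t$ for $t\ge2$. Let $\widehat J=J^{g(|P|)}$, where $P$ is the fiber variable on a model copy of $T^*\Sigma$. This structure is cylindrical for $|P|\ge2$. Define $\varrho=\varrho(|P|)$ by $\varrho(0)=0$ and $\varrho'(t)=t/g(t)^2$. By \eqref{dc} we have $d^c\varrho=\lambda/g$. As $g\ge tg'$, the function $\varrho$ is plurisubharmonic. It tends to infinity with $|P|$.

We say that $J\in\cj$ is \emph{$\kappa$-stretched on $N_r$} if it equals $\widehat J$ there under the identification $P=p/\kappa$. We always assume $4\kappa\le r\le r_0$. Such structures exist in $\cj$, since $\widehat J$ preserves the collar cylinders.

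\begin{lemma}\label{pieces}
Let $J$ be $\kappa$-stretched on $N_r$ and let $D$ be a leaf. Choose $r'\in[r/2,r]$ such that $D$ and $\partial D$ are transverse to $\{|p|=r'\}$. Each component $Z$ of $D\cap N_{r'}$ is one of the following:
\begin{enumerate}
\item a disk disjoint from $\partial D$;
\item a half-disk with its diameter on $F_-$ or $F_+$;
\item a rectangle with one side on $F_-$ and the opposite side on $F_+$.
\end{enumerate}
There is at most one rectangle, and in the model a path joining its two sides projects to a path homotopic to $\alpha$. In all cases $\int_Zdd^c\varrho\le2A/r$.
\end{lemma}

\begin{proof}
The curve $\partial D$ consists of one arc in each face and two further arcs, which avoid $N_{r'}$. Let $Y$ be a component of the closure of $D\setminus N_{r'}$ containing neither of these further arcs. The form $\lambda'$ vanishes on the faces. On the rest of $\partial Y$ it is a positive multiple of $d^c|p|^2$, and $|p|$ decreases in the outward direction. Stokes' theorem would then give $Y$ negative area.

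So no such $Y$ exists. It follows that $Z$ has no holes, that it meets each face in at most one arc, and that there cannot be two rectangles.

A path across a rectangle is homotopic in $D$ to an arc of $\partial D$, which lies over $\alpha$. By Lemma \ref{top} it has the same homotopy class in the model. Finally, Stokes' theorem gives $\int_Zdd^c\varrho=\operatorname{area}(Z)/r'$.
\end{proof}

\subsubsection{The broken leaves.}

Over the band, write $(x,y,\mathsf u,\mathsf v)$ for the model coordinates, so that $(\mathsf u,\mathsf v)=(u,v)/\kappa$. The strips on which $y$ and $\mathsf v$ are constant are $\widehat J$-holomorphic.

\begin{lemma}\label{limit}
Fix $r$ and $R$, and let $\kappa_n\to0$. Let $Z_n$ be components as in Lemma \ref{pieces}, for structures which are $\kappa_n$-stretched on $N_r$, and suppose that each $Z_n$ meets $\{|P|\le R\}$. Then $Z_n$ is a rectangle for large $n$. A subsequence converges smoothly, with multiplicity one on each compact subset of the model, to a strip $\{y=0,\ \mathsf v=c\}$.
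\end{lemma}

\begin{proof}
We view $Z_n$ as a $\widehat J$-holomorphic map $w_n$ into the model. By Lemma \ref{pieces} the integrals of $dd^c\varrho$ are bounded. Hence so are the actions of the level curves of $|P|$, and the Hofer energies.

\medskip
\noindent{\bf 1. Gradient bounds.}
On conformal disks in $Z_n$, and on half-disks with diameter on $F_\pm$, the derivatives of $w_n$ satisfy uniform interior bounds in the cylindrical metric. Otherwise rescaling produces a nonconstant finite energy plane, or half-plane with boundary on a fiber, in the model or in the symplectization of its boundary. By exactness its image is unbounded. By Hofer \cite{ho} and Abbas \cite{abb}, it is then asymptotic along a sequence of circles or half-circles to a closed Reeb orbit or a Reeb chord. This gives a contractible geodesic loop, and there are none.

\medskip
\noindent{\bf 2. The shape of $Z_n$.}
Double $Z_n$ across its sides on $F_\pm$. A disk or half-disk gives a disk, and a rectangle $[0,1]\times[a_n,b_n]$ gives an annulus. As $d^c\varrho$ vanishes on fibers, $\varrho\circ w_n$ extends by reflection to a subharmonic function on the double, with bounded total mass. Its boundary value is a constant $\varrho_n\to\infty$. Choose $\zeta_n\in Z_n$ with $|P|\le R$. If $\mathcal G_n$ is the Green's function of the double with pole $\zeta_n$, then
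$$\varrho_n-\varrho(w_n(\zeta_n))=\int\mathcal G_n\,dd^c(\varrho\circ w_n).$$

Suppose that the double is a disk, or that it is an annulus and $\zeta_n$ stays at bounded distance from its boundary. Then there is a conformal disk centered at $\zeta_n$ such that $\mathcal G_n$ is uniformly bounded outside the concentric disk of half the radius. On the smaller disk, normalized to unit size, Step 1 bounds the density of $dd^c(\varrho\circ w_n)$. So the integral is bounded, a contradiction.

Thus $Z_n$ is a rectangle, and every point with bounded $|P|$ is far from both of its free sides. Translate $\zeta_n$ to height $0$. A subsequence then converges in $C^\infty_{\rm loc}$ to a finite energy strip $w$, defined on $[0,1]\times\RR$, with bounded gradient and boundary on $F_-\cup F_+$.

\medskip
\noindent{\bf 3. The ends of the limit.}
The mean $M(t)$ of $\varrho\circ w$ over $[0,1]\times\{t\}$ is convex. If it were bounded along an end, that end would stay in a compact set and have finite area. The lengths of the cross-cuts would then tend to zero, which is impossible as they join $F_-$ to $F_+$. So $M\to\infty$ at both ends, and $w$ is proper.

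The corresponding means for $w_n$ are also convex. Together with Steps 1 and 2, this shows that all points of $Z_n$ with bounded $|P|$ have bounded height. So $w$ accounts for all of $Z_n$ in any compact subset of the model.

By \cite{abb}, along suitable sequences $t\to\pm\infty$ the cross-cuts of $w$ project to curves converging to geodesics between the ends of $\alpha$. These geodesics are homotopic to $\alpha$, and hence equal to it.

\medskip
\noindent{\bf 4. Identification of the limit.}
Fix $0<|y_0|<\epsilon$ and $\mathsf v_0\in\RR$, and extend the strip $\{y=y_0,\ \mathsf v=\mathsf v_0\}$ over the infinite cylinders to a proper holomorphic plane. By Step 3, we can exhaust the domain of $w$ by rectangles whose boundaries lie over the band $|y|<|y_0|$. The part of the model over this band is contractible and disjoint from the plane, and $\pi_2(\Sigma)=0$. So the intersection number of each rectangle with the plane is zero. By positivity, $w$ avoids the plane.

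Hence $w$ meets the part of the model over the band $|y|<\epsilon$ only in $\{y=0\}$. By connectedness it lies entirely in $\{y=0\}$. The complex tangencies of this hypersurface are tangent to the strips $\mathsf v=c$, so $w$ maps properly onto one of them. Each side of this strip is covered by a single side of the domain, so the degree is one.
\end{proof}

\subsubsection{A family of standard leaves.}

Let $J$ be $\kappa$-stretched on $N_{r_0}$. For $|c|\le1$, the leaf $D_{\kappa c}(J)$ passes through the point $(\mathsf u,\mathsf v)=(0,c)$ of $F_-$. We apply Lemmas \ref{pieces} and \ref{limit} with $\kappa$ sufficiently small. The leaf then contains a graph
$$y+i\mathsf v=G_c(x,\mathsf u),\qquad 0\le x\le2,\quad|\mathsf u|\le3,$$
and has no other points in $\{|P|\le3\}$. The function $G_c-ic$ is as $C^1$-small as we like, and $G_c$ is purely imaginary on the sides $x=0,2$.

The variation $\xi=\partial_cG_c|_{c=0}$ vanishes nowhere. We have no estimate for it, but we can determine its homotopy class. As the leaves are disjoint, the quotients $(G_c-G_0)/c$, $0<c\le1$, deform $\xi$ to a function close to $i$, through nowhere vanishing functions which are imaginary on the sides. Therefore $\xi=ie^\ell$ for a smooth complex function $\ell$ which is real on both sides.

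Let $\chi(\mathsf u)$ be a cutoff equal to $0$ for $|\mathsf u|\le1$ and to $1$ for $|\mathsf u|\ge2$. Replace $G_c$ by
$$G'_c=\chi\cdot(G_c-c\,\xi)+ic\,e^{\chi\ell}.$$
This equals $ic$ for $|\mathsf u|\le1$, equals $G_c$ for $|\mathsf u|\ge2$, and is imaginary on the sides. Moreover $G'_0=\chi G_0$ is $C^1$-small, and $\partial_cG'_c|_{c=0}=ie^{\chi\ell}$ vanishes nowhere. So for some small $c_0>0$ we obtain disjoint embedded symplectic disks $D'_c$, $|c|\le c_0$, with boundary on $S$. They foliate a hypersurface which agrees near $L$ with $\{y=0\}$. It meets $L$ exactly in the arc $\Phi(\alpha)$, and this arc lies in $D'_0$.

Next we make the $D'_c$ holomorphic. Over the band, $\widehat J$ is block diagonal for the splitting into the $(x,\mathsf u)$-plane and the $(y,\mathsf v)$-plane. Along the graphs, add the off-diagonal block, from the first plane to the second, which makes their tangent planes complex. This block is small, and it vanishes where the graphs are already holomorphic. Extend it by a cutoff supported in $\{3/4\le|\mathsf u|\le3\}$. The resulting structure $J'$ is tame and still preserves the $(y,\mathsf v)$-plane. Hence $J'\in\cj$.

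\subsubsection{Completion of the proof.}

Put $r_1=\kappa\min(c_0,1/2)$. On $N_{r_1}$ we have $J'=J^\kappa$, and the disks $D'_c$ meet $N_{r_1}$ only in strips on which $y=0$ and $v$ is constant. These strips are holomorphic for every $J^\gamma$. So, by changing only the function $\gamma$ inside $N_{r_1}$, we obtain for every small $\kappa'$ a structure $J''\in\cj$ which is $\kappa'$-stretched on $N_{r_1/2}$ and makes all the $D'_c$ holomorphic.

By Lemma \ref{fill}(4), the $D'_c$ are leaves of $J''$. Their boundaries cover $F_\pm\cap N_{r_1}$. The boundary of every other leaf therefore avoids $N_{r_1}$, and all its components in Lemma \ref{pieces} are disks. By Lemma \ref{limit}, if $\kappa'$ is small enough then none of these other leaves meets $L$.

The hypersurface of $J''$ thus meets $L$ transversally in the single arc $\Phi(\alpha)$, which lies in one leaf. It agrees with $H_0$ near the two ends of this arc, and the rest of $S$ is disjoint from $L$. So the modification of Lemma \ref{straight}, made in a thin enough layer, does not change its intersection with $L$. No characteristic meets a leaf twice, and hence the resulting wall is adapted to $L$.

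Finally we join $J_0$ to $J''$ in $\cj$. Lemmas \ref{fill} and \ref{straight} give the required path of walls. The constants in Lemma \ref{limit} depend only on the fixed model and on $A$ and $r$, so they are uniform when $L$ varies in a family. This proves Proposition \ref{walls}. \qed

\begin{thebibliography}{99}

\bibitem{abb} C. Abbas, Finite energy surfaces and the chord problem, \emph{Duke Math. J.} 96 (1999).

\bibitem{ab} M. Abouzaid, Nearby Lagrangians with vanishing Maslov class, \emph{Invent. Math.} 189 (2012).

\bibitem{abh} N. Adaloglou, G. Bargall\'o i G\'omez and J. Hauber, The nearby Lagrangian conjecture for pinwheels, arXiv:2605.22473.

\bibitem{cdr} L. C\^ot\'e and G. Dimitroglou Rizell, Symplectic rigidity of fibers in cotangent bundles of open Riemann surfaces, \emph{Math. Ann.} 385 (2023).

\bibitem{dr} G. Dimitroglou Rizell, The classification of Lagrangians nearby the Whitney immersion, \emph{Geom. Topol.} 23 (2019).

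\bibitem{dgi} G. Dimitroglou Rizell, E. Goodman and A. Ivrii, Lagrangian isotopy of tori in $S^2\times S^2$ and $\mathbb{C}P^2$, \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem{es} C. Earle and A. Schatz, Teichm\"uller theory for surfaces with boundary, \emph{J. Differential Geom.} 4 (1970).

\bibitem{el} Y. Eliashberg, Filling by holomorphic discs and its applications, in \emph{Geometry of low-dimensional manifolds 2}, Cambridge Univ. Press, 1990.

\bibitem{ep} Y. Eliashberg and L. Polterovich, Local Lagrangian 2-knots are trivial, \emph{Ann. of Math.} 144 (1996).

\bibitem{eps} D. B. A. Epstein, Curves on 2-manifolds and isotopies, \emph{Acta Math.} 115 (1966).

\bibitem{gwy} Y. Gao, W. Wu and T. Yuan, Nearby Lagrangians in the cotangent bundle of the Klein bottle, arXiv:2611.01506.

\bibitem{gz} H. Geiges and K. Zehmisch, Eliashberg's proof of Cerf's theorem, \emph{J. Topol. Anal.} 2 (2010).

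\bibitem{gr} M. Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985).

\bibitem{he} J. Hempel, \emph{3-Manifolds}, Ann. of Math. Studies 86, Princeton Univ. Press, 1976.

\bibitem{hi04} R. Hind, Lagrangian spheres in $S^2\times S^2$, \emph{Geom. Funct. Anal.} 14 (2004).

\bibitem{hi12} R. Hind, Lagrangian unknottedness in Stein surfaces, \emph{Asian J. Math.} 16 (2012).

\bibitem{hi24} R. Hind, On the Gromov width of complements of Lagrangian tori, arXiv:2405.03866.

\bibitem{hk} R. Hind and E. Kerman, Packing Lagrangian tori, \emph{Geom. Topol.} 28 (2024).

\bibitem{ho} H. Hofer, Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three, \emph{Invent. Math.} 114 (1993).

\bibitem{hls} H. Hofer, V. Lizan and J.-C. Sikorav, On genericity for holomorphic curves in four-dimensional almost-complex manifolds, \emph{J. Geom. Anal.} 7 (1997).

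\bibitem{kr} T. Kragh, Parametrized ring-spectra and the nearby Lagrangian conjecture, with an appendix by M. Abouzaid, \emph{Geom. Topol.} 17 (2013).

\bibitem{ms} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{oa} OpenAI, A counterexample to the nearby Lagrangian conjecture, preprint, 2026.

\bibitem{th} B. Thomson, The Legendrian Hopf link has exactly two Lagrangian fillings, arXiv:2506.15111.

\bibitem{wang} Z.-X. Wang, Local unknottedness of planar Lagrangians with boundary, arXiv:2108.04337.

\end{thebibliography}

\end{document}
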